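\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amstext,amsfonts,amsthm,amssymb,bbm,hyperref}

\def\Sp{\operatorname{Sp}}
\def\Res{\operatorname{Res}}
\def\Sol{\operatorname{Sol}}
\def\dist{\operatorname{dist}}
\def\mes{\operatorname{mes}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defin}{Definition}[section]
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cl}[defin]{Claim}
\newtheorem{lemma}[defin]{Lemma}

\begin{document}

\title{The exact decay rate of Anderson-localised\\ eigenfunctions on a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, almost surely, every eigenfunction of a random Schr\"odinger operator on a strip decays at exactly the rate given by the slowest Lyapunov exponent, and that this is so along each row of the strip. This settles a conjecture on which Goldsheid and Sodin obtained partial results for regular distributions of the potential. We need no regularity (Bernoulli potentials are allowed), and a finite logarithmic moment suffices. In the same generality, we show that the spectrum is pure point and simple.
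\end{abstract}

\section{Introduction}

Fix $W \geq 1$ and an i.i.d.\ sequence $V(n)$, $n \in \mathbb Z$, of real symmetric $W \times W$ matrices with
\begin{equation}\label{eq:model} \mathbb E \log (1 + \|V(0)\|) < \infty~. \end{equation}
We study the self-adjoint operator
\[ (H\psi)(n) = \psi(n+1) + V(n)\psi(n) + \psi(n-1)~, \]
acting either in $\ell_2(\mathbb Z_+ \to \mathbb C^W)$ with the convention $\psi(-1) = 0$ (the one-sided strip), or in $\ell_2(\mathbb Z \to \mathbb C^W)$ (the two-sided strip). In terms of $\Psi(n) = \binom{\psi(n)}{\psi(n-1)}$, the equation $H\psi = \lambda\psi$ reads
\[ \Psi(n+1) = T_n(\lambda)\Psi(n)~, \qquad T_n(\lambda) = \begin{pmatrix} \lambda - V(n) & -\mathbbm 1 \\ \mathbbm 1 & 0 \end{pmatrix} \in \Sp(2W, \mathbb R)~. \]
For real solutions on the one-sided strip, the boundary condition is $\Psi(0) \in F_0 = \mathbb R^W \times \{0\}$. Put $\Phi_{b,a} = T_{b-1} \cdots T_a$ and $\Phi_{a,b} = \Phi_{b,a}^{-1}$ for $a \leq b$, and $\Phi_n = \Phi_{n,0}$. Writing $s_1 \geq s_2 \geq \cdots$ for the singular values, define the Lyapunov exponents
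\[ \gamma_j(\lambda) = \lim_{n \to \infty} \frac1n \mathbb E \log s_j(\Phi_n(\lambda)) = -\gamma_{2W+1-j}(\lambda)~. \]
Our only assumption besides (\ref{eq:model}) is that
\begin{equation}\label{eq:zcond}
\text{for each $\lambda \in \mathbb R$, the support of $T_0(\lambda)$ generates a Zariski-dense subgroup of $\Sp(2W, \mathbb R)$.}
\end{equation}
By \cite{G95}, this holds if the matrices in the support of $V(0)$ have no common non-trivial invariant subspace and two of them differ by a matrix of rank one. In particular, it holds for the Anderson model on the strip with any non-constant single-site distribution \cite{GM}.

\medskip
Suppose for a moment that $\mathbb E \|V(0)\|^\eta < \infty$ for some $\eta > 0$. Anderson localisation is then well understood. For $W = 1$ it goes back to Goldsheid, Molchanov and Pastur \cite{GMP} and, for singular distributions, to Carmona, Klein and Martinelli \cite{CKM}. The strip was treated by Goldsheid \cite{G80} and Lacroix \cite{Lacr} in the regular case, and by Klein, Lacroix and Speis \cite{KLS} and Macera and Sodin \cite{MS} without regularity. According to the last two works, almost surely the spectrum is pure point and all the eigenpairs obey
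\begin{equation}\label{eq:upperbd} \limsup_{n \to \infty} \frac1n \log \|\psi(n)\| \leq -\gamma_W(\lambda)~. \end{equation}
For $W = 1$, Hurtado \cite{Hur} has extended localisation to a class of distributions with heavier tails.

A conjecture, which Goldsheid and Sodin \cite{GS} trace back to the 1980s, asserts the matching lower bound: almost surely, for all the eigenpairs,
\begin{equation}\label{eq:conj} \liminf_{n \to \infty} \frac1n \log \big(\|\psi(n)\| + \|\psi(n+1)\|\big) \geq -\gamma_W(\lambda)~. \end{equation}
With $\gamma_1$ in place of $\gamma_W$, this follows from the work of Craig and Simon \cite{CS}. The best results known to us for $W \geq 2$ are those of \cite{GS}, where $V(0)$ is required to have a bounded, compactly supported density on a suitable analytic manifold. It is proved there that (\ref{eq:conj}) holds with $\limsup$ in place of $\liminf$. It is also proved that (\ref{eq:conj}) holds with $\gamma_W$ replaced by a number $\gamma_* \in (\gamma_W, \gamma_1)$, given by
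\[ \gamma_* = \frac{2\gamma_1 + \gamma_2}{3} \quad (W = 2)~, \qquad \Big( (W-1)\gamma_* - \sum_{j < W} \gamma_j \Big)_+ + \gamma_* = \gamma_1 \quad (W \geq 3)~. \]

\medskip
We prove the conjecture in a stronger, coordinatewise form.

\begin{thm}\label{thm:1}
Assume (\ref{eq:model}) and (\ref{eq:zcond}). On both the one-sided and the two-sided strip, the following holds almost surely.
\begin{enumerate}
\item[(a)] The spectrum of $H$ is pure point, and all the eigenvalues are simple.
\item[(b)] For every eigenpair $H\psi = \lambda\psi$ and every $\alpha \in \{1, \cdots, W\}$,
\[ \lim_{|n| \to \infty} \frac{1}{|n|} \log |\psi(n)_\alpha| = -\gamma_W(\lambda)~. \]
\end{enumerate}
\end{thm}

In the notation of \cite{GS}, this gives $\gamma_*^+ = \gamma_*^- = \gamma_W$. The bound (\ref{eq:upperbd}) is not used in the proof; we derive it under the weaker assumption (\ref{eq:model}). The earlier proofs of simplicity known to us \cite{Sim,KM,NNS} rely on absolute continuity of the distribution.

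On the one-sided strip, the lower bound holds for all the energies at once, whether or not they are eigenvalues, and with a common constant.

\begin{thm}\label{thm:2}
Assume (\ref{eq:model}) and (\ref{eq:zcond}), and let $R, \epsilon > 0$. Almost surely there exists $c > 0$ such that for all $\lambda \in [-R, R]$, $n \geq 0$ and $v, w \in F_0$
\[ \|\Phi_n(\lambda) v\| \geq c \, e^{-(\gamma_W(\lambda) + \epsilon) n} \|v\|~, \qquad \|\Phi_n(\lambda) v \wedge \Phi_n(\lambda) w\| \geq c \, e^{-\epsilon n} \|v \wedge w\|~. \]
\end{thm}

Let us describe the argument. A solution decays too fast after time $n$ only if the $W$-dimensional space $\Phi_n(\lambda) F_0$ nearly meets the $(W-1)$-dimensional space which is most contracted by the subsequent transfer matrices. Such an intersection has codimension two, and there is only one parameter, $\lambda$. (Its non-generic nature is among the heuristic reasons for the conjecture given in \cite{GS}.) The difficulty is that the degree of the curve $\lambda \mapsto \Phi_n(\lambda) F_0$ grows with $n$. However, the relevant energies lie in $O(n)$ exponentially short windows, which are determined by the potential before time $n$. On each window, $\Phi_n(\lambda)$ can be replaced with a Taylor polynomial \emph{whose degree does not depend on $n$}. The dangerous subspaces then lie near an algebraic hypersurface of bounded degree. Zariski density makes such neighbourhoods uniformly improbable, however singular the distribution may be.

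The construction of the windows follows the single-scale proofs of localisation \cite{Buc,JZ,GorKl}, and is closest to \cite{MS} and \cite[Section 5]{GS}. Polynomial approximation and semi-algebraic sets are familiar tools in quasi-periodic localisation since the work of Bourgain and Goldstein \cite{BG}. We do not need to know whether the $W-1$ largest singular values have Lyapunov behaviour at all the energies, a question raised in \cite{GS,GS2}.

Section~\ref{s:prelim} contains the estimates on products of random matrices. In Section~\ref{s:res} we construct the windows and prove the upper bound. Theorems~\ref{thm:2} and \ref{thm:1} are proved in Sections~\ref{s:2} and \ref{s:1}, respectively.

\medskip
Two remarks on the hypotheses are in order. First, (\ref{eq:model}) is just the integrability condition of the multiplicative ergodic theorem, while (\ref{eq:zcond}) can not simply be dropped: for diagonal $V(n)$ the strip splits into $W$ chains, each with its own decay rate. Second, the proofs allow for random hopping, and thus also settle the version of the conjecture stated in \cite[Remark 1.1]{MS}; see Section~\ref{s:hop}.

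\section{Preliminaries}\label{s:prelim}

\paragraph{Notation and standard facts} Let $J = \left(\begin{smallmatrix} 0 & -\mathbbm 1 \\ \mathbbm 1 & 0 \end{smallmatrix}\right)$ and $\omega(v, w) = \langle Jv, w\rangle$. For a subspace $L \subset \mathbb R^{2W}$, let $S(L)$ be its unit sphere, $\pi_L$ the orthogonal projection onto $L$, and $L^\omega = (JL)^\perp$. The subspace is Lagrangian if $L^\omega = L$; an example is $F_0$. Put $s_{\min}(g|_L) = \min_{w \in S(L)} \|gw\|$. For symplectic $g$ and any $v$,
\begin{equation}\label{eq:dual}
\dist(v, (gL)^\omega) = \max_{w \in S(gL)} |\omega(v, w)| \leq \frac{\|g^{-1} v\|}{s_{\min}(g|_L)}~,
\end{equation}
because $\omega(v, w) = \omega(g^{-1}v, g^{-1}w)$. The group $\mathbb U = \Sp(2W, \mathbb R) \cap \operatorname{SO}(2W, \mathbb R)$ is the unitary group of $\mathbb R^{2W} \simeq \mathbb C^W$.

All our estimates on transfer matrices use only the following properties:
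\begin{equation}\label{eq:props}\left[\begin{split}
&\text{$T_n(\cdot)$ are i.i.d.\ affine maps from $\mathbb R$ to $\Sp(2W, \mathbb R)$ which satisfy (\ref{eq:zcond}),}\\
&\text{and $\mathbb E \log \|T_0(\lambda)\| < \infty$ for each $\lambda$.}
\end{split}\right.\end{equation}
Since $g^{-1} = -J g^\top J$ for symplectic $g$, the \emph{reversed sequence} $(T_{-n-1}^{-1})_{n \in \mathbb Z}$ also satisfies (\ref{eq:props}), and has the same Lyapunov exponents.

We use three classical consequences of (\ref{eq:props}). By the Goldsheid--Margulis theorem (\cite{GM}; see also \cite[Chapter 10]{BQ}),
\[ \gamma_1(\lambda) > \cdots > \gamma_W(\lambda) > 0~. \]
By the Furstenberg--Kifer theorem \cite{FKif}, applied to the irreducible components of the wedge powers, the functions $\gamma_j(\lambda)$ are continuous. The third fact is the Oseledets theorem, which we recall below.

From now on we fix $\lambda_0 \in \mathbb R$, abbreviate $\gamma_j = \gamma_j(\lambda_0)$ and $\gamma = \gamma_W(\lambda_0)$, and fix
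\begin{equation}\label{eq:eps} 0 < \epsilon \leq \tfrac1{10} \min(\gamma, \, \gamma_{W-1} - \gamma)~, \end{equation}
where the second term is omitted if $W = 1$. The constants $C, c > 0$ in probability estimates may depend on these choices, and may change from line to line. Let $\mathcal F_n$ be the $\sigma$-algebra generated by $T_i(\cdot)$, $i < n$.

\paragraph{The Oseledets flag} Let $E_j^\ell$ be the span of the right singular vectors of $\Phi_\ell(\lambda_0)$ belonging to its $j$ smallest singular values. The Oseledets theorem (see \cite{Ru}) states that almost surely, as $\ell \to \infty$,
\begin{equation}\label{eq:osel}
\frac1\ell \log s_j(\Phi_\ell(\lambda_0)) \to \gamma_j~, \qquad E_j^\ell \to E_j = \Big\{ v : \limsup_{n \to \infty} \frac1n \log \|\Phi_n(\lambda_0) v\| \leq -\gamma_j \Big\}~.
\end{equation}
We set $E_0^\ell = E_0 = \{0\}$. As $\omega$ is preserved and the exponents are distinct, $E_{2W-j} = E_j^\omega$. Let $\mathcal G$ be the set of all full flags with this property. Identifying a flag with the tuple of its orthogonal projections, we view $\mathcal G$ as a real algebraic set, on which $\Sp(2W, \mathbb R)$ acts by regular maps. The action of $\mathbb U$ is transitive. Hence $\mathcal G$ is a compact connected analytic manifold, and in particular it is irreducible.

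Denote by $\nu$ the distribution of the flag $E = (E_j)$. The next lemma is known (cf.\ \cite{GM,GQX}). We recall the proof, the idea of which is due to Furstenberg \cite{Fur}.

\begin{lemma}\label{l:null} Every proper algebraic subset of $\mathcal G$ is $\nu$-null. \end{lemma}

\begin{proof}
The flag $T_0(\lambda_0) E$ has distribution $\nu$ and is independent of $T_0$. Therefore $\nu(Z) = \mathbb E \, \nu(T_0(\lambda_0) Z)$ for Borel sets $Z$. Let $d$ be the least dimension of an irreducible algebraic set of positive measure. Distinct irreducible sets of dimension $d$ intersect in a null set. Thus the supremum of their measures is attained, and only on finitely many sets $Z_1, \cdots, Z_r$. By the identity above, $T_0(\lambda_0)$ almost surely permutes these sets. The stabiliser of $\bigcup Z_i$ is a Zariski-closed subgroup, so by (\ref{eq:zcond}) it is all of $\Sp(2W, \mathbb R)$. Hence $\bigcup Z_i = \mathcal G$ and $d = \dim \mathcal G$.
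\end{proof}

\paragraph{A geometric lemma} Let $\mathcal P_{k,d}$ be the space of polynomials of degree $\leq k$ in one variable whose coefficients are real $2W \times d$ matrices. For $P \in \mathcal P_{k,d}$, define the cone swept out by $P$ and its conic neighbourhood:
\[ \mathcal C(P) = \{ P(t) x : t \in \mathbb R, \, x \in \mathbb R^d \}~, \qquad \mathcal C_\rho(P) = \{ v : \|v - w\| \leq \rho \|v\| \text{ for some } w \in \mathcal C(P) \}~. \]

\begin{lemma}\label{l:geom}
Suppose that either $k = 0$, $1 \leq d \leq W$ and $j = 2W - d$, or $k \geq 1$, $d = W$ and $j = W-1$. For any $p > 0$ there exists $\rho \in (0, 1/4)$ such that for every $P \in \mathcal P_{k,d}$
\[ \mathbb P \big\{ \dist(v, E_j) \geq 2\rho \|v\| \text{ for all } v \in \mathcal C_\rho(P) \big\} \geq 1 - p~. \]
\end{lemma}

It is essential that no bound is imposed on the coefficients of $P$.

\begin{proof}
The case $j = 0$ is trivial, so let $j \geq 1$. Put $Z(P) = \{ G \in \mathcal G : G_j \cap \mathcal C(P) \neq \{0\} \}$.

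First, we show that $Z(P)$ has empty interior. The unit vectors of $\mathcal C(P)$ are exhausted by the sets
\[ \Sigma_r = \left\{ \frac{P(t)x}{\|P(t)x\|} \, : \, |t| \leq r, \ x \in S(\mathbb R^d), \ \|P(t)x\| \geq \frac1r \right\}~, \quad r = 1, 2, \cdots \]
Each $\Sigma_r$ is a Lipschitz image of a subset of $S(\mathbb R^d)$ (if $k = 0$) or of $[-r, r] \times S(\mathbb R^W)$ (if $k \geq 1$). In both cases the parameter space has dimension $2W - j - 1$, so $\Sigma_r$ has an $s$-net of cardinality $O(s^{-(2W-j-1)})$ as $s \to 0$. Let $G$ be a random flag with the $\mathbb U$-invariant distribution. Since $\mathbb U$ is transitive on the sphere, $G_j$ passes within distance $s$ of a given unit vector with probability $O(s^{2W-j})$. Thus $G_j$ meets $\Sigma_r$ with probability $O(s)$, that is, with probability zero. So $Z(P)$ is null for the invariant measure.

Second, we enclose $Z(P)$ in a hypersurface of bounded degree. By the Tarski--Seidenberg theorem (projections of semi-algebraic sets are semi-algebraic, see \cite{BCR}), the set $\{ (P, G) : G \in Z(P) \}$ is semi-algebraic. Membership in it is therefore decided by the signs of finitely many polynomials $q_i(P, G)$. Given $P$, let $q_P$ be the product of those $q_i(P, \cdot)$ which do not vanish identically on $\mathcal G$. Then $q_P \not\equiv 0$ on $\mathcal G$, and its degree is at most $\Delta = \sum_i \deg q_i$. If $G \in Z(P)$ and $q_P(G) \neq 0$, all the signs are constant near $G$, so $G$ is an interior point of $Z(P)$. This is impossible, hence $q_P$ vanishes on $Z(P)$. We normalise it so that $\max_{\mathcal G} |q_P| = 1$.

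Third, we use compactness. The restrictions to $\mathcal G$ of the polynomials $q$ of degree $\leq \Delta$ with $\max_{\mathcal G} |q| = 1$ form a compact subset $\mathcal Q$ of $C(\mathcal G)$. There exists $s > 0$ such that
\begin{equation}\label{eq:sublevel} \nu \{ |q| \leq s \} \leq p \quad \text{for all } q \in \mathcal Q~. \end{equation}
Indeed, otherwise a uniform limit $q \in \mathcal Q$ of counterexamples would satisfy $\nu\{|q| \leq s\} \geq p$ for every $s > 0$, in contradiction with Lemma~\ref{l:null}. By equicontinuity of $\mathcal Q$, we can choose $\rho \in (0, 1/4)$ so that $|q(UG) - q(G)| \leq s$ for all $q \in \mathcal Q$, $G \in \mathcal G$ and $U \in \mathbb U$ with $\|U - \mathbbm 1\| \leq 6\rho$.

Now suppose that $\dist(v, E_j) < 2\rho$ for a unit vector $v \in \mathcal C_\rho(P)$. Then there are unit vectors $e \in E_j$ and $w \in \mathcal C(P)$ with $\|e - w\| \leq 6\rho$. There is $U \in \mathbb U$ with $Ue = w$ and $\|U - \mathbbm 1\| = \|e - w\|$: take an element of $\operatorname{SU}(2)$ acting in a complex plane containing $e$ and $w$, or a scalar if $W = 1$. Then $UE \in Z(P)$, whence $|q_P(E)| \leq s$. By (\ref{eq:sublevel}), this has probability at most $p$.
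\end{proof}

\paragraph{Blocks of fixed length} The geometric lemma yields estimates on a product of a large but fixed number of matrices.

\begin{lemma}\label{l:block} Let $p > 0$.
\begin{enumerate}
\item[(a)] There exist $\ell \geq 1$ and $r > 0$ such that for every subspace $L$ of dimension $d \in \{1, \cdots, W\}$, with probability $\geq 1 - p$,
\[ s_{\min}(\Phi_\ell(\lambda)|_L) \geq e^{(\gamma_d - \epsilon)\ell} \quad \text{whenever } |\lambda - \lambda_0| \leq r~. \]
\item[(b)] For each $k \geq 1$ there exist $\ell \geq 1$ and $\rho, r > 0$ such that for every $P \in \mathcal P_{k,W}$ the following holds with probability $\geq 1-p$. Whenever $|\lambda - \lambda_0| \leq r$, $X \subset \mathcal C_\rho(P)$ is a linear subspace, and $v, w \in X$,
\[ \|\Phi_\ell(\lambda) v\| \geq e^{-(\gamma + \epsilon)\ell} \|v\|~, \qquad \|\Phi_\ell(\lambda) v \wedge \Phi_\ell(\lambda) w\| \geq e^{-\epsilon \ell} \|v \wedge w\|~. \]
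\end{enumerate}
\end{lemma}

These events are semi-algebraic, hence Borel, conditions on $L$ or $P$ and the coefficients of $T_0, \cdots, T_{\ell-1}$. The lemma thus applies conditionally to any block $[n, n+\ell)$ when $L$ or $P$ is $\mathcal F_n$-measurable.

\begin{proof}
Take $\rho$ from Lemma~\ref{l:geom}, with $p/2$ in place of $p$. In (a) we view $L$ as the cone of a constant polynomial, and take the smallest $\rho$ over $d$. Write $g = \Phi_\ell(\lambda_0)$. Using (\ref{eq:osel}), choose $\ell$ so large that $\rho^2/4 \geq e^{-\epsilon\ell/2}$ and that, with probability $\geq 1 - p/4$,
\[ |\log s_i(g) - \gamma_i \ell| \leq \epsilon\ell/2~, \qquad \|\pi_{E_i^\ell} - \pi_{E_i}\| \leq \rho \qquad \text{for all } i~. \]
Then choose $r$ so that, with probability $\geq 1 - p/4$, we have $\|\Phi_\ell(\lambda) g^{-1} - \mathbbm 1\| \leq 1/2$ for all $|\lambda - \lambda_0| \leq r$. Intersect these two events with the one from Lemma~\ref{l:geom}. On the intersection, every unit vector $v \in \mathcal C_\rho(P)$ satisfies $\dist(v, E_j^\ell) \geq \rho$, and so
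\[ \|\Phi_\ell(\lambda) v\| \geq \tfrac12 \|gv\| \geq \tfrac\rho2 \, s_{2W-j}(g)~. \]
This proves (a) and the first inequality in (b).

For the second one, we may assume that $\dim X = 2$. The smaller singular value of $\Phi_\ell(\lambda)|_X$ is at least $\frac\rho2 s_{W+1}(g)$. Choose $v \in S(X)$ orthogonal to the line $E_W^\ell \ominus E_{W-1}^\ell$. Then $\dist(v, E_W^\ell) = \dist(v, E_{W-1}^\ell) \geq \rho$, so the larger singular value is at least $\frac\rho2 s_W(g)$. Since $s_W(g) s_{W+1}(g) = 1$, the product of the two is at least $\rho^2/4$.
\end{proof}

\paragraph{Large deviations} We do not have exponential moments for $\log \|T_n\|$. To get around this, we separate the effect of large matrices, which does not depend on the energy. Let
\[ Y_i = \log \max_{z \in \mathbb C, \, |z - \lambda_0| \leq 2} \|T_i(z)\| \geq 0~, \qquad \kappa = \mathbb E Y_0 + 1 > \gamma_1~. \]
Choose $K \geq \kappa$ with $\mathbb E (Y_0 - K)_+ < \epsilon/2$, and from now on set $p = \epsilon/(8K)$. Call an integer interval $[a, b)$ \emph{tame} if
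\[ \sum_{a \leq i < b} Y_i \leq \kappa (b-a)~, \qquad \sum_{a \leq i < b} (Y_i - K)_+ \leq \frac\epsilon2 (b-a)~. \]
By the strong law of large numbers, almost surely
\begin{equation}\label{eq:tame}
\text{for each $\theta > 0$ and all large $N$, every interval in $[-N, N]$ of length $\geq \theta N$ is tame.}
\end{equation}
All the intervals whose tameness we need in Sections~\ref{s:res}--\ref{s:1} are of this kind. On a tame interval,
\begin{equation}\label{eq:crude}
\|\Phi_{b,a}(z)^{\pm1}\| \leq e^{\kappa(b-a)}~, \qquad \|\Phi_{b,a}(\lambda)^{\pm1} - \Phi_{b,a}(\lambda')^{\pm1}\| \leq e^{\kappa(b-a)} |\lambda - \lambda'|
\end{equation}
for $|z - \lambda_0| \leq 2$ and $\lambda, \lambda' \in [\lambda_0 - 1, \lambda_0 + 1]$. The second bound follows from the first by the Cauchy estimate.

\begin{lemma}\label{l:count}
Split $[a, b)$ into consecutive blocks of length $\ell$, followed by a shorter remainder. Suppose that each block $[n, n+\ell)$ is declared good or bad in an $\mathcal F_{n+\ell}$-measurable way, and is bad with probability $\leq p$ conditionally on $\mathcal F_n$. Let $B \subset [a,b)$ be the complement of the good blocks. Then
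\[ \mathbb P \{ |B| > 4p(b-a) \} \leq C e^{-c(b-a)}~, \]
where $C, c$ depend only on $p$ and $\ell$. If $|B| \leq 4p(b-a)$ and $[a,b)$ is tame, then $\sum_{i \in B} Y_i \leq \epsilon(b-a)$.
\end{lemma}

\begin{proof}
Let $h$ be the number of blocks, and $\zeta$ the number of bad ones. Successive conditioning gives $\mathbb E e^\zeta \leq (1 + 2p)^h$, so $\mathbb P\{\zeta > 3ph\} \leq e^{-ph}$. If $\zeta \leq 3ph$ and $b - a \geq \ell/p$, then $|B| \leq 4p(b-a)$; shorter intervals are absorbed in $C$. The last assertion follows from $Y_i \leq K + (Y_i - K)_+$.
\end{proof}

\begin{lemma}\label{l:largedev}
There is an interval $I = [\lambda_0 - r, \lambda_0 + r]$, $0 < r \leq 1$, on which $|\gamma_W(\lambda) - \gamma| \leq \epsilon$, and such that for all $\lambda \in I$, all $a < b$, either sign, and every subspace $L$ of dimension $d \in \{1, \cdots, W\}$
\[ \mathbb P \left\{ [a,b) \text{ is tame}, \ \ s_{\min}(\Phi_{b,a}(\lambda)^{\pm1}|_L) < e^{(\gamma_d - 3\epsilon)(b-a)} \right\} \leq C e^{-c(b-a)}~. \]
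The same holds if $\lambda$ and $L$ are random and $\mathcal F_a$-measurable.
\end{lemma}

\begin{proof}
Take $\ell$ and $r$ from Lemma~\ref{l:block}(a). Call a block $[n, n+\ell)$ good if the conclusion of that lemma holds for $\Phi_{n+\ell,n}$ and the subspace $\Phi_{n,a}(\lambda) L$. A step $i \in B$ shrinks a vector by a factor of at most $e^{Y_i}$. So, if $[a,b)$ is tame, then outside the exceptional event of Lemma~\ref{l:count}
\[ \frac{1}{b-a} \log s_{\min}(\Phi_{b,a}(\lambda)|_L) \geq (\gamma_d - \epsilon)(1 - 4p) - \epsilon \geq \gamma_d - 3\epsilon~. \]
For the inverse, apply this to the reversed sequence. Finally, decrease $r$ as needed. The last assertion follows by independence.
\end{proof}

\section{Resonant energies and the upper bound}\label{s:res}

Let $\Sol(\lambda)$ be the space of real sequences $\Psi(n) = \Phi_n(\lambda) \Psi(0)$ such that
\[ \limsup_{|n| \to \infty} \frac{1}{|n|} \log \|\Psi(n)\| \leq 0~. \]
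On the one-sided strip we take $n \geq 0$ and require $\Psi(0) \in F_0$. Set
\[ \beta = \gamma - 4\epsilon \geq \tfrac35 \gamma~, \qquad n' = \lfloor \epsilon n / \kappa \rfloor~, \]
and consider the following quadratic form on $\mathbb R^{2W}$:
\[ Q_{a,n}(\lambda)[v] = e^{-2\beta n} \|\Phi_{a-n,a}(\lambda) v\|^2 + e^{-2\beta n'} \|\Phi_{a+n',a}(\lambda) v\|^2 - \|v\|^2~. \]
When it is positive definite, every solution grows from the site $a$ in at least one direction.

\begin{cl}\label{cl:single} For $\lambda \in I$, $a \in \mathbb Z$ and $n \geq 1$,
\[ \mathbb P \big\{ [a-n, a) \text{ and } [a, a+n') \text{ are tame}, \ Q_{a,n}(\lambda) \text{ is not positive definite} \big\} \leq C e^{-cn}~. \]
\end{cl}

\begin{proof}
We may assume that $n$ is large. The subspace $L = \Phi_{a,a-n}(\lambda) F_0$ is Lagrangian and $\mathcal F_a$-measurable. By Lemma~\ref{l:largedev}, it suffices to prove positivity when the two intervals are tame and
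\[ s_{\min}(\Phi_{a,a-n}(\lambda)|_{F_0}) \geq e^{(\beta + \epsilon) n}~, \qquad s_{\min}(\Phi_{a+n',a}(\lambda)|_L) \geq e^{(\beta + \epsilon) n'}~. \]
Suppose that $Q_{a,n}(\lambda)[v] \leq 0$ for a unit vector $v$. Then $\|\Phi_{a-n,a}(\lambda) v\| \leq e^{\beta n}$, and (\ref{eq:dual}) gives $\dist(v, L) \leq e^{-\epsilon n}$. Therefore
\[ \|\Phi_{a+n',a}(\lambda) v\| \geq (1 - e^{-\epsilon n}) e^{(\beta + \epsilon) n'} - e^{\kappa n' - \epsilon n} > e^{\beta n'}~, \]
which is a contradiction.
\end{proof}

On the two-sided strip, let $Q_m = Q_{0,m}$. On the one-sided strip, let $Q_m(\lambda)$ be the form $e^{-2\beta m} \|\Phi_m(\lambda) v\|^2 - \|v\|^2$ on $F_0$. Define
\[ \Res_m = \{ \lambda \in I : Q_m(\lambda) \text{ is not positive definite} \}~, \qquad \Lambda_m = \{ \lambda \in I : \det Q_m(\lambda) = 0 \}~, \]
with the convention that $\Lambda_m = \varnothing$ if the determinant vanishes identically. The determinant is a polynomial of degree $\leq 4Wm$. Listing $\Lambda_m$ in increasing order and padding the list with $\lambda_0$, we obtain $4Wm$ random energies, each of which is $\mathcal F_m$-measurable. Union bounds over $\Lambda_m$ will refer to this list.

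If $\Psi \in \Sol(\lambda)$, then $Q_m(\lambda)[\Psi(0)] \to -\|\Psi(0)\|^2$. Hence
\begin{equation}\label{eq:isres}
\lambda \in I~, \ \Sol(\lambda) \neq \{0\} \quad \Longrightarrow \quad \lambda \in \Res_m \text{ for all large } m~.
\end{equation}

\begin{cl}\label{cl:windows} There is a deterministic $\delta > 0$ such that almost surely, for all large $m$, every point of $\Res_m$ lies within distance $e^{-\delta m}$ of $\Lambda_m$.
\end{cl}

\begin{proof}
Let $\Omega_m$ be the event that the intervals entering the definition of $Q_m$ are tame. By the Fubini theorem and Claim~\ref{cl:single} (or Lemma~\ref{l:largedev}, on the one-sided strip), $\mathbb E [\mathbbm 1_{\Omega_m} \mes \Res_m] \leq C e^{-2\delta m}$ for some $\delta > 0$. The Chebyshev inequality, the Borel--Cantelli lemma and (\ref{eq:tame}) show that almost surely $\mes \Res_m < e^{-\delta m} < \mes I$ for all large $m$. Then, within distance $e^{-\delta m}$ of any $\lambda \in \Res_m$, there is a point of $I$ at which $Q_m$ is positive definite. In particular, $\det Q_m \not\equiv 0$. The least eigenvalue of $Q_m$ vanishes somewhere on the segment joining this point to $\lambda$.
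\end{proof}

\begin{prop}\label{p:upper} Almost surely, for all $\lambda \in I$ and $\Psi \in \Sol(\lambda)$,
\[ \limsup_{|a| \to \infty} \frac{1}{|a|} \log \|\Psi(a)\| \leq -\beta~. \]
\end{prop}

\begin{proof}
By reversal, it is enough to consider $a \to +\infty$. Set
\begin{equation}\label{eq:scales}
\theta = \min\Big(\frac14, \frac{\delta}{4\kappa}\Big)~, \qquad m = \lfloor a/2 \rfloor~, \qquad n = \lfloor \theta a \rfloor~.
\end{equation}
Since $a - n \geq m$, the form $Q_{a,n}(\cdot)$ is independent of $\Lambda_m$. Apply Claim~\ref{cl:single}, the union bound, the Borel--Cantelli lemma and (\ref{eq:tame}): almost surely, for all large $a$, the form $Q_{a,n}(\lambda')$ is positive definite at every $\lambda' \in \Lambda_m$.

Let $\lambda \in I$ and $0 \neq \Psi \in \Sol(\lambda)$. For large $a$, (\ref{eq:isres}) and Claim~\ref{cl:windows} provide $\lambda' \in \Lambda_m$ with $|\lambda - \lambda'| \leq e^{-\delta m}$. By (\ref{eq:crude}),
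\begin{equation}\label{eq:transfer}
\|\Phi_{b,a}(\lambda) - \Phi_{b,a}(\lambda')\| \leq e^{\kappa n - \delta m} = o(1)~, \qquad b \in \{a - n, \, a + n'\}~.
\end{equation}
Thus the inequality $Q_{a,n}(\lambda')[\Psi(a)] > 0$ implies, for large $a$, that
\[ \tfrac12 \|\Psi(a)\| \leq e^{-\beta n} \|\Psi(a-n)\| + e^{-\beta n'} \|\Psi(a+n')\|~. \]
Consequently, the number $\xi = \limsup_{a \to +\infty} \frac1a \log \|\Psi(a)\| \in [-\kappa, 0]$ satisfies
\[ \xi \leq \max \Big( \xi - \theta(\beta + \xi), \ \xi - \frac{\epsilon\theta}{\kappa} (\beta - \xi) \Big)~. \]
The second term is smaller than $\xi$, hence $\beta + \xi \leq 0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:2}}\label{s:2}

We state the main step so that it covers both strips. For a large integer $N$, let
\[ m = m(N) = N - \Big\lfloor \frac{\beta N}{2\kappa} \Big\rfloor~, \quad \text{so that} \quad \frac N2 \leq m < N~, \quad \kappa(N - m) \leq \beta m~. \]
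Let $A = \lceil 10\kappa/\gamma \rceil$. Put $M = 0$ on the one-sided strip, and $M = Am$ on the two-sided one. Fix a finite set $\mathcal N \ni F_0$ of Lagrangian subspaces such that for each Lagrangian $F'$ there is $F \in \mathcal N$ with $\|\pi_F - \pi_{F'}\| \leq 1/2$.

\begin{cl}\label{cl:main}
There exist $\rho > 0$ and an open interval $I'$, $\lambda_0 \in I' \subset I$, such that almost surely the following holds for all large $N$. Let $\lambda \in I' \cap \Res_m$ and $F \in \mathcal N$, and let $X \subset \mathbb R^{2W}$ be a subspace such that
\begin{equation}\label{eq:near}
\dist\big(\Phi_n(\lambda) v, \, \Phi_{n,-M}(\lambda) F\big) \leq \frac\rho2 \|\Phi_n(\lambda) v\| \qquad (v \in X, \ m \leq n \leq N)~.
\end{equation}
Then for all $v, w \in X$
\begin{equation}\label{eq:step}\begin{split}
\|\Phi_N(\lambda) v\| &\geq e^{-(\gamma + 2\epsilon)(N-m)} \|\Phi_m(\lambda) v\|~, \\
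\|\Phi_N(\lambda) v \wedge \Phi_N(\lambda) w\| &\geq e^{-3\epsilon(N-m)} \|\Phi_m(\lambda) v \wedge \Phi_m(\lambda) w\|~.
\end{split}\end{equation}
\end{cl}

\begin{proof}
Let $k = \lceil 2\kappa(A+2)/\delta \rceil$, and take $\ell, \rho, r$ from Lemma~\ref{l:block}(b). Let $I'$ be the interior of $I \cap [\lambda_0 - r, \lambda_0 + r]$. None of these choices depends on $N$.

For each $F \in \mathcal N$ fix a linear isometry $\iota_F : \mathbb R^W \to F$. For $\lambda' \in \Lambda_m$ and $m \leq n \leq N$, let $P_{n,\lambda',F} \in \mathcal P_{k,W}$ be the Taylor polynomial of order $k$ of the function $z \mapsto \Phi_{n,-M}(z) \iota_F$ at $\lambda'$. This polynomial is $\mathcal F_n$-measurable.

Split $[m, N)$ into blocks of length $\ell$ and a remainder. Call a block $[n, n+\ell)$ good for $(\lambda', F)$ if the conclusion of Lemma~\ref{l:block}(b) holds for $\Phi_{n+\ell,n}$ and $P_{n,\lambda',F}$. Apply Lemma~\ref{l:count} to each of the $O(N)$ pairs $(\lambda', F)$. By the Borel--Cantelli lemma and (\ref{eq:tame}), almost surely, for all large $N$, the complement $B(\lambda', F)$ of the good blocks satisfies
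\begin{equation}\label{eq:loss}
\sum_{i \in B(\lambda', F)} Y_i \leq \epsilon (N - m) \qquad \text{for all } \lambda' \in \Lambda_m~, \ F \in \mathcal N~.
\end{equation}

Now let $\lambda$, $F$ and $X$ be as in the claim. By Claim~\ref{cl:windows}, there is $\lambda' \in \Lambda_m$ with $|\lambda - \lambda'| \leq e^{-\delta m} \leq 1/2$. Let $m \leq n \leq N$. The interval $[-M, n)$ is tame, and its length is at most $(A+2)m$. By (\ref{eq:crude}) and the Cauchy estimates in the disc $|z - \lambda'| \leq 1$,
\[ \|\Phi_{n,-M}(\lambda) \iota_F - P_{n,\lambda',F}(\lambda)\| \leq 2 e^{\kappa(A+2)m - \delta(k+1)m}~. \]
If $y = \Phi_{n,-M}(\lambda) \iota_F x$, then $\|x\| \leq e^{\kappa(A+2)m} \|y\|$, again by (\ref{eq:crude}). By the choice of $k$, we obtain for large $N$
\[ \|y - P_{n,\lambda',F}(\lambda) x\| \leq 2 e^{-\delta m} \|y\| \leq \frac\rho2 \|y\|~. \]
Take for $y$ the orthogonal projection of $\Phi_n(\lambda) v$, $v \in X$, onto $\Phi_{n,-M}(\lambda) F$. Together with (\ref{eq:near}), this shows that
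\[ \Phi_n(\lambda) X \subset \mathcal C_\rho(P_{n,\lambda',F})~. \]
Hence the inequalities of Lemma~\ref{l:block}(b) apply to $\Phi_n(\lambda) X$ on every block $[n, n+\ell)$ which is good for $(\lambda', F)$. At any other step $i$, lengths shrink by a factor of at most $e^{Y_i}$, and areas by a factor of at most $e^{2Y_i}$. Multiplying these bounds and using (\ref{eq:loss}), we arrive at (\ref{eq:step}).
\end{proof}

To prove the theorem, consider the one-sided strip. For $\lambda \in I'$ and $v \in S(F_0)$, let
\[ f(N) = e^{(\gamma + 2\epsilon)N} \|\Phi_N(\lambda) v\|~. \]
Let $N$ exceed a sufficiently large random threshold $N_0$, which does not depend on $\lambda$ or $v$. If $\lambda \in \Res_m$, we apply Claim~\ref{cl:main} with $X = F = F_0$. The left-hand side of (\ref{eq:near}) is then zero, and we get $f(N) \geq f(m)$. If $\lambda \notin \Res_m$, the definition of $Q_m$ and (\ref{eq:crude}) give
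\begin{equation}\label{eq:nonres} s_{\min}(\Phi_N(\lambda)|_{F_0}) \geq e^{\beta m - \kappa(N-m)} \geq 1~. \end{equation}
In either case $f(N) \geq \min(1, f(m))$. By induction, for all $N \geq 0$,
\[ f(N) \geq \min_{0 \leq n \leq N_0} f(n) \geq \exp\Big( -\sum_{0 \leq i < N_0} Y_i \Big)~. \]
The same induction applies to $e^{3\epsilon N} \|\Phi_N(\lambda) v \wedge \Phi_N(\lambda) w\|$ for orthonormal $v, w \in F_0$, by the second line of (\ref{eq:step}) and by (\ref{eq:nonres}).

Since $\gamma \leq \gamma_W(\lambda) + \epsilon$ on $I$, both inequalities of the theorem hold on $I'$ with $3\epsilon$ in place of $\epsilon$. Here $\lambda_0$ is arbitrary and $\epsilon$ is arbitrarily small, so it remains to cover $[-R, R]$ by finitely many such intervals. \qed

\section{Proof of Theorem~\ref{thm:1}}\label{s:1}

\paragraph{Decay of the norm, and the spectrum} We work on the event of full probability on which (\ref{eq:tame}), Proposition~\ref{p:upper} and Claim~\ref{cl:main} hold. Let $\lambda \in I'$ with $\Sol(\lambda) \neq \{0\}$, and let $X = \{ \Psi(0) : \Psi \in \Sol(\lambda) \}$. We check that the hypotheses of Claim~\ref{cl:main} are satisfied for all large $N$. By (\ref{eq:isres}), $\lambda \in \Res_m$. On the one-sided strip, (\ref{eq:near}) holds with $F = F_0$.

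On the two-sided strip, write the singular value decomposition
\[ \Phi_{0,-M}(\lambda) = U \operatorname{diag}(\Sigma, \Sigma^{-1}) \, U'~, \qquad U, U' \in \mathbb U~, \quad \Sigma \geq \mathbbm 1~. \]
The Lagrangian subspace $F' = (U')^{-1} F_0$ satisfies $\|\Phi_{0,-M}(\lambda) x\| \geq \|\pi_{F'} x\|$ for all $x$. Choose $F \in \mathcal N$ with $\|\pi_F - \pi_{F'}\| \leq 1/2$. Then
\[ s_{\min}(\Phi_{n,-M}(\lambda)|_F) \geq \tfrac12 e^{-\kappa n} \qquad (m \leq n \leq N)~. \]
Proposition~\ref{p:upper}, applied to a basis of $\Sol(\lambda)$, shows that for large $N$ we have $\|\Psi(-M)\| \leq e^{-\gamma M/2} \|\Psi(0)\|$ for all $\Psi \in \Sol(\lambda)$. Also, $\|\Psi(0)\| \leq e^{\kappa n} \|\Psi(n)\|$. By (\ref{eq:dual}),
\[ \dist\big(\Psi(n), \Phi_{n,-M}(\lambda) F\big) \leq 2 e^{\kappa n} \|\Psi(-M)\| \leq 2 e^{2\kappa n - \gamma M/2} \|\Psi(n)\| \leq 2 e^{-\kappa m} \|\Psi(n)\|~, \]
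where we used that $n \leq 2m$ and $\gamma M \geq 10 \kappa m$. This proves (\ref{eq:near}).

Thus (\ref{eq:step}) holds for all large $N$. Iterate it along $N, m(N), m(m(N)), \cdots$ until a fixed finite range is reached. We obtain
\begin{equation}\label{eq:infs}
\inf_{N \geq 0} e^{(\gamma + 2\epsilon)N} \|\Psi(N)\| > 0~, \qquad \inf_{N \geq 0} e^{3\epsilon N} \|\Psi_1(N) \wedge \Psi_2(N)\| > 0
\end{equation}
for any non-zero $\Psi \in \Sol(\lambda)$ and any linearly independent $\Psi_1, \Psi_2 \in \Sol(\lambda)$. As $2\beta > 3\epsilon$, the second relation is incompatible with Proposition~\ref{p:upper}. Hence $\dim \Sol(\lambda) = 1$. By the first relation and Proposition~\ref{p:upper}, all the limit points of $\frac1N \log \|\Psi(N)\|$ lie within $5\epsilon$ of $-\gamma_W(\lambda)$.

For each integer $h \geq 1$, cover $\mathbb R$ by countably many intervals $I'$ constructed with $\epsilon \leq 1/h$, and intersect all the corresponding events. On the two-sided strip, do the same for the reversed sequence. We conclude that almost surely, for every $\lambda \in \mathbb R$ and $0 \neq \Psi \in \Sol(\lambda)$,
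\begin{equation}\label{eq:limit}
\dim \Sol(\lambda) = 1~, \qquad \lim_{|n| \to \infty} \frac{1}{|n|} \log \|\Psi(n)\| = -\gamma_W(\lambda)~.
\end{equation}

By the Schnol--Berezanskii theorem \cite{Ber}, the spectral measures of $H$ are carried by the set of $\lambda$ for which $H\psi = \lambda\psi$ has a non-zero polynomially bounded solution. The real and imaginary parts of such a solution give elements of $\Sol(\lambda)$. By (\ref{eq:limit}), each such $\lambda$ is a simple eigenvalue. There are only countably many eigenvalues, so (a) follows.

\paragraph{Individual coordinates} The upper bound in (b) is contained in (\ref{eq:limit}). For the lower bound we return to fixed $\lambda_0$ and $\epsilon$, and fix a unit vector $u \in \mathbb R^{2W}$.

\begin{cl}\label{cl:coord} Almost surely, for every $\lambda \in I$ and $\Psi \in \Sol(\lambda)$,
\[ |\omega(\Psi(a), u)| \geq e^{-5\epsilon a} \|\Psi(a)\| \quad \text{for all large } a~. \]
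\end{cl}

\begin{proof}
Let $m$ and $n$ be as in (\ref{eq:scales}), and fix a subspace $D_0 \subset F_0$ of dimension $W-1$. For $\lambda' \in \Lambda_m$, put
\[ D = \Phi_{a,a-n}(\lambda') D_0~, \qquad L = (D + \mathbb R u)^\omega~. \]
If $u \in D$, put $L = F_0$ instead. Then $L$ is $W$-dimensional and $\mathcal F_a$-measurable. Almost surely, for all large $a$ and all $\lambda' \in \Lambda_m$:
\begin{enumerate}
\item[(i)] $\|\Phi_{a,a-n}(\lambda') w\| \geq e^{(\gamma + 7\epsilon) n} \|w\|$ for $w \in D_0$;
\item[(ii)] $\|\Phi_{a-n',a}(\lambda') w\| \leq \|w\|$ for $w \in D$;
\item[(iii)] $\|\Phi_{a-n',a}(\lambda') u\| \geq 2$;
\item[(iv)] $\|\Phi_{a+n',a}(\lambda') w\| \geq 2\|w\|$ for $w \in L$.
\end{enumerate}
Each of these follows from Lemma~\ref{l:largedev}, the union bound over $\Lambda_m$, the Borel--Cantelli lemma and (\ref{eq:tame}). In (i) we use that $\gamma_{W-1} \geq \gamma + 10\epsilon$. In (ii) the lemma is applied to $\Phi_{a,a-n'}(\lambda')$ and the subspace $\Phi_{a-n',a-n}(\lambda') D_0$. In (iii) it is applied to the inverse of this matrix and the line $\mathbb R u$. For $W = 1$, (i) and (ii) are trivial.

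Let $u^\perp = u - \pi_D u$. By (ii) and (iii), $\|\Phi_{a-n',a}(\lambda') u^\perp\| \geq 1$, whence
\begin{equation}\label{eq:uperp} \|u^\perp\| \geq e^{-\kappa n'} \geq e^{-\epsilon n}~. \end{equation}
In particular, $u \notin D$.

Now let $\lambda \in I$, $0 \neq \Psi \in \Sol(\lambda)$, and $v = \Psi(a)/\|\Psi(a)\|$. For large $a$, choose $\lambda' \in \Lambda_m$ with $|\lambda - \lambda'| \leq e^{-\delta m}$. Since $0 < \gamma_W(\lambda) \leq \gamma + \epsilon$, and both $n$ and $n'$ grow linearly with $a$, (\ref{eq:limit}) and (\ref{eq:transfer}) give
\begin{equation}\label{eq:both}
\|\Phi_{a-n,a}(\lambda') v\| \leq e^{(\gamma + 2\epsilon) n}~, \qquad \|\Phi_{a+n',a}(\lambda') v\| \leq 1
\end{equation}
for large $a$. By the first inequality, (i) and (\ref{eq:dual}), we have $|\omega(v, w)| \leq e^{-5\epsilon n} \|w\|$ for all $w \in D$.

Suppose that also $|\omega(v, u)| \leq e^{-5\epsilon n}$. Then $|\omega(v, u^\perp)| \leq 2 e^{-4\epsilon n} \|u^\perp\|$ by (\ref{eq:uperp}). As $D + \mathbb R u$ is the orthogonal sum of $D$ and $\mathbb R u^\perp$, it follows that $\dist(v, L) \leq 3 e^{-4\epsilon n}$. Now (iv) and (\ref{eq:crude}) yield
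\[ \|\Phi_{a+n',a}(\lambda') v\| \geq 2 (1 - 3 e^{-4\epsilon n}) - 3 e^{\kappa n' - 4\epsilon n} > 1 \]
for large $a$, in contradiction with (\ref{eq:both}). Hence $|\omega(v, u)| > e^{-5\epsilon n} \geq e^{-5\epsilon a}$.
\end{proof}

Take $u = J e_\alpha$, where $e_\alpha$ is the $\alpha$-th vector of the standard basis, so that $\omega(\Psi(a), u) = \psi(a)_\alpha$. Claim~\ref{cl:coord} and (\ref{eq:limit}) show that
\[ \liminf_{a \to +\infty} \frac1a \log |\psi(a)_\alpha| \geq -\gamma_W(\lambda) - 5\epsilon \]
for all the eigenpairs with $\lambda \in I$. The reversed sequence gives the same bound at $-\infty$. Covering $\mathbb R$ as before, we obtain (b). \qed

\section{On random hopping}\label{s:hop}

Let $(V(n), \Gamma(n))$ be i.i.d.\ pairs of real $W \times W$ matrices, with $V(n)$ symmetric and $\Gamma(n)$ invertible. Consider the operator and the transfer matrices
\[\begin{split}
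(H\psi)(n) &= \Gamma(n) \psi(n+1) + V(n) \psi(n) + \Gamma(n-1)^\top \psi(n-1)~, \\
T_n(\lambda) &= \begin{pmatrix} \Gamma(n)^{-1} (\lambda - V(n)) & -\Gamma(n)^{-1} \\ \Gamma(n)^\top & 0 \end{pmatrix}~.
\end{split}\]

\begin{thm}\label{thm:3}
Assume that $\mathbb E \log(1 + \|V(0)\| + \|\Gamma(0)\| + \|\Gamma(0)^{-1}\|) < \infty$ and that these transfer matrices satisfy (\ref{eq:zcond}). Then the conclusions of Theorems~\ref{thm:1} and \ref{thm:2} hold.
\end{thm}

\begin{proof}
The matrices $T_n$ satisfy (\ref{eq:props}), and they propagate the vectors $\Psi(n) = \binom{\psi(n)}{\Gamma(n-1)^\top \psi(n-1)}$. So all the estimates above remain valid, and only their link to $H$ has to be checked. Almost surely $\sum \|\Gamma(n)\|^{-1} = \infty$ on each half-line. By Carleman's criterion \cite[Chapter VII]{Ber}, $H$ is then essentially self-adjoint on the finitely supported sequences, so square-summable solutions are eigenfunctions. Also, $\log \|\Gamma(n)\| = o(|n|)$ almost surely, so polynomially bounded solutions $\psi$ still give elements of $\Sol(\lambda)$.
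\end{proof}

The hypotheses of Theorem~\ref{thm:3} follow from assumptions (A)--(C) of \cite{MS}; the Zariski density is verified in Section~3.2 of that paper.

\end{document}
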